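# Moore's curvature singularity for the Birkhoff–Rott equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1979 Moore predicted that a flat vortex sheet with a sinusoidal perturbation of amplitude $\varepsilon$ develops a singularity of order $3/2$ at the time $T$ given by $1+T/2+\log T=\log(4/\varepsilon)$. We prove this for the full Birkhoff–Rott equation and all small $\varepsilon$. We obtain the singular time up to $O(1/T)$, the exact exponent, Moore's coefficient, and the local space-time profile. No symmetry is assumed. The solution is constructed as a series whose terms solve linear problems and are bounded by the Catalan numbers.

## 1. Introduction

A periodic vortex sheet $z(\alpha,t)\in\mathbb C$, parametrized by circulation and with $z-\alpha$ of period $2\pi$, obeys the Birkhoff–Rott equation

$$\partial_t\bar z(\alpha,t)=\frac1{4\pi i}\,\mathrm{p.v.}\!\int_0^{2\pi}\cot\frac{z(\alpha,t)-z(\beta,t)}2\,d\beta. \tag{1}$$

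Moore [12] took $z(\alpha,0)=\alpha+i\varepsilon\sin\alpha$ and kept only the lowest power of $\varepsilon$ in each Fourier mode. He predicted that the Fourier coefficients decay like $n^{-5/2}$, so that the curvature is infinite, at the time $T$ defined by

$$1+T/2+\log T=\log(4/\varepsilon). \tag{2}$$

The prediction is supported by computations [10, 11, 15] and by formal asymptotics [7, 13, 14].

### Previous rigorous results

- Analytic data have a unique local analytic solution (Sulem, Sulem, Bardos and Frisch [16]).
- For small sinusoidal data, Caflisch and Orellana [2] proved existence up to time $(1-o(1))T$. This does not show that a singularity forms.
- Duchon and Robert [8] and Caflisch and Orellana [3] constructed analytic solutions that become singular. There the singularity is prescribed, with an essentially arbitrary exponent, and the initial datum is an output of the construction.
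- Singularities of local approximating systems were analysed by Caflisch and Semmes [4] and by Caflisch, Ercolani, Hou and Landis [1].

To my knowledge, it has not been proved that Moore's datum produces a curvature singularity, or that (1) selects the exponent $3/2$. Eggers and Fontelos [9] describe the latter as an unresolved selection problem. We settle both questions for small amplitude.

### The result

Write the datum as $\partial_\alpha z^0=e^{p^0}$ with $p^0$ periodic. Its linearly unstable component is $u^0=\operatorname{Re}p^0-\operatorname{Im}p^0$. Call $z^0$ **$(K,\varepsilon)$-admissible** if

$$\widehat{u^0}(\pm1)=-\varepsilon/2,\qquad |\widehat{p^0}(n)|\le(K\varepsilon)^{|n|}\quad(n\ne0).$$

The phase in the first condition can be arranged by translating $\alpha$.

**Theorem.** For every $K\ge1$ there are $\varepsilon_0,C>0$ with the following property. Let $z^0$ be $(K,\varepsilon)$-admissible with $0<\varepsilon\le\varepsilon_0$, and define $T$ by (2). Then there are $T_*,\alpha_*\in\mathbb R$ and $\kappa\in\mathbb C$ with

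$$|T_*-T|+|\alpha_*|+|\kappa-1|\le C/T$$

such that:

**(a)** The analytic solution of (1) exists on $[0,T_*)$. Its derivative $z_\alpha$ extends continuously to $t=T_*$, and $\|z_\alpha(\cdot,t)-1\|_{C^{1/2}}\le C/T$ on $[0,T_*]$.

**(b)** The function $z(\cdot,T_*)$ is real analytic outside $\alpha_*+2\pi\mathbb Z$.

**(c)** Put $\Theta=\dfrac{T_*-t}{2|z_\alpha(\alpha_*,T_*)|^2}+i(\alpha-\alpha_*)$. As $\Theta\to0$ with $t\le T_*$,

$$\frac{z_{\alpha\alpha}}{z_\alpha}=-\frac{\sqrt2\,(1-i)}{T}\operatorname{Im}\big(\kappa\,\Theta^{-1/2}\big)+o\big(|\Theta|^{-1/2}\big).$$

**(d)** Uniformly in $\alpha$,

$$z_\alpha(\alpha,T_*)=1-\frac{2(1-i)}T\sum_{n\ge1}\frac{n^{n-1}e^{-n}}{n!}\cos n(\alpha-\alpha_*)+O(T^{-2}).$$

The curvature is $\operatorname{Im}(z_{\alpha\alpha}/z_\alpha)/|z_\alpha|$. By (c), its maximum near $\alpha_*$ grows like $(T_*-t)^{-1/2}$. At time $T_*$ its size is comparable to $|\alpha-\alpha_*|^{-1/2}$, so the singularity has order exactly $3/2$. Since $n^{n-1}e^{-n}/n!\sim(2\pi)^{-1/2}n^{-3/2}$, the profile in (d) has Moore's coefficients.

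For Moore's datum, $\partial_\alpha z^0$ is a constant multiple of $(1+\frac{i\varepsilon'}2e^{i\alpha})(1+\frac{i\varepsilon'}2e^{-i\alpha})$ with $\varepsilon'=\varepsilon+O(\varepsilon^3)$. It is therefore $(1,\varepsilon')$-admissible, and replacing $\varepsilon$ by $\varepsilon'$ changes $T$ by $O(\varepsilon^2)$. The same factorization covers every datum $\alpha+\varepsilon(b_1e^{i\alpha}+b_2e^{-i\alpha})$ with fixed $b_1,b_2$ that contains the growing linear mode. Up to translation, admissibility also persists under perturbations of $p^0$ that are small in the norm $\sup_{n\ne0}\varepsilon^{-|n|}|\hat p(n)|$. In this sense the singularity is stable.

### Method

Cheng, Granero-Belinchón, Shkoller and Wilkening [6] solve nonlinear water wave models by expanding in the steepness, solving a recursion of linear problems in analytic spaces, and summing with the Catalan numbers. We use such a Catalan summation in the last step of our construction, to solve a fixed-point equation (Section 6). Two choices let the construction reach the singular time.

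First, the small parameter is the final steepness $\delta=1/T$. Second, we expand the *inverse* of the unstable component about an explicit solution of the complex Burgers equation. The inverse stays twice differentiable when the sheet becomes singular.

The characteristic picture is due to Moore [13] and Caflisch and Orellana [2]. Hodograph unfoldings of branch points appear in [1]. Our boundary-distance weights follow Nagumo's approach to the Cauchy–Kovalevskaya theorem [17].

**Conventions.** Implicit constants depend only on $K$. A constant $L\ge1$ will be fixed in Section 6. We take $\delta$ small in terms of $K$ and $L$, and in particular $L^3\delta\le\delta^{1/2}$. Primes denote derivatives in the variable $\xi$ introduced below. We write

$$[\alpha]=\min(1,\operatorname{dist}(\alpha,2\pi\mathbb Z)),\qquad \varphi^*(\alpha)=\overline{\varphi(\bar\alpha)}.$$

## 2. The equations

Let $p=\log z_\alpha$, $q=\bar p$, $c=\frac12e^{-p-q}$ and $\Lambda=|\partial_\alpha|$. Differentiating (1) and integrating by parts gives

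$$\partial_te^{q}=-\frac{e^{p(\alpha)}}{4\pi i}\,\mathrm{p.v.}\!\int_0^{2\pi}\cot\frac{z(\alpha)-z(\beta)}2\,e^{-p(\beta)}p_\alpha(\beta)\,d\beta .$$

Equivalently, $q_t=ic(\Lambda p+E[p])$, where

$$E[p](\alpha)=\frac1{2\pi}\int_0^{2\pi}k(\alpha,\beta)\,p_\alpha(\beta)\,d\beta,\qquad k=e^{2p(\alpha)-p(\beta)}\cot\frac{z(\alpha)-z(\beta)}2-\cot\frac{\alpha-\beta}2,$$

and $z$ is any primitive of $e^p$. By conjugation, $p_t=-ic(\Lambda q+E[q])$. Put

$$u=\tfrac{1+i}2p+\tfrac{1-i}2q,\qquad v=\tfrac{1-i}2p+\tfrac{1+i}2q,$$

and let $E_u,E_v$ be the same combinations of $E[p],E[q]$. Then $u+v=p+q$, $\ p=\frac{1-i}2u+\frac{1+i}2v$, and

$$u_t=c(\Lambda u+E_u),\qquad v_t=-c(\Lambda v+E_v).$$

Let $P$ be the projection onto negative frequencies, and set $f=Pu$, $g=Pv$. Then

$$f_t=\mathcal F:=P\big(c(\Lambda u+E_u)\big),\qquad g_t=\mathcal G:=-P\big(c(\Lambda v+E_v)\big). \tag{3}$$

Conversely, suppose that (3) holds, that $q=\bar p$, and that $e^p$ has mean one. Then $q_t-ic(\Lambda p+E[p])$ depends only on $t$. Multiplying by $e^q$ and averaging shows that it vanishes. So a suitable primitive of $e^p$ solves (1).

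For $\operatorname{Im}\alpha>0$, the nonnegative-frequency part of $\varphi$ is

$$Q\varphi(\alpha)=\frac1{2\pi}\int_0^{2\pi}\frac{\varphi(\beta)\,d\beta}{1-e^{i(\alpha-\beta)}}.$$

Since $\Lambda u=if_\alpha+Q\Lambda u$, the analytic continuations of $\mathcal F,\mathcal G$ above the real axis are

$$\mathcal F=icf_\alpha+S_u,\qquad \mathcal G=-icg_\alpha-S_v, \tag{4}$$

where

$$S_u(\alpha)=\frac1{2\pi}\int_0^{2\pi}\frac{c(\alpha)-c(\beta)}{1-e^{i(\alpha-\beta)}}\Lambda u(\beta)\,d\beta+cE_u-Q(cE_u),$$

and $S_v$ is defined in the same way.

We introduce two unknown parameters $\sigma,\nu$ in order to place the singularity at $(0,T)$. We replace $p^0$ by $p^0(\cdot+\sigma)$, and we write physical time as $(1+2\delta\nu)t$. The only change in (3) and (4) is that from now on

$$c=(\tfrac12+\delta\nu)e^{-p-q}.$$

## 3. Shrinking domains and linear estimates

For $0\le t\le T$ put

$$\mu=\delta t,\quad y=(\tfrac12+\delta)(T-t),\quad y_1=\min(1,y),\quad w=\xi e^{\mu(1-\xi)},\quad \rho=|1-\mu\xi|.$$

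The relations $f=-2\delta\xi$ and $\alpha=i(y+\log w)$ define a solution of the Burgers equation $f_t=\frac i2(1-f)f_\alpha$. Its branch point reaches the real axis at $t=T$, $\xi=1$. This is the solution about which we expand.

Define

$$\omega(t)=e^{-y/2}y^{-3/4}+(e^{-t/2}+\delta)(1-\mu)^{-1/2},\qquad m(t)=\delta e^{-t/2}+L\delta^2 .$$

Then $\omega\ge\delta$, $\int_0^T\omega\asymp1$ and $m\lesssim\delta$. Let

$$\theta(t)=\frac1{40}\Big(1+\int_0^t\omega\Big/\int_0^T\omega\Big),$$

so that $\frac1{40}\le\theta\le\frac1{20}$ and $\dot\theta\asymp\omega$. Finally set

$$\ell=1+\frac{1-\mu}2-|\xi|-\theta\rho,\qquad d=\ell/\rho,\qquad D_t=\{\xi:\ell>0\}.$$

The function $\ell$ is concave in $\xi$, so $D_t$ is convex. It lies in $\{|\xi|<3/2\}$ and contains $\{|\xi|\le1/2\}$, where $\ell\asymp\rho\asymp1$. We call $\{0<d\le1/20\}$ the **layer**.

**Lemma 1.**

1. In $D_t$ we have $\mu|\xi|<1$ and
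$$\operatorname{Re}(1-\mu\xi)\ge\rho/40,\qquad1-\mu\le2\rho,\qquad|1-\xi|\le4\rho,\qquad d\le5.$$
For $t<T$ we have $d\ge9/20$ on the interval $[0,1]$.
2. In $D_t$ we have $\partial_t\ell\le-\dot\theta\rho$, so the domains shrink. In the layer, $\partial_td\le-\dot\theta$.
3. In the layer, $|\xi|\ge4/5$ and $\log|w|\ge\rho^2/8$.
4. For $\xi_1,\xi_2\in D_t$, $\ |w(\xi_1)-w(\xi_2)|\asymp|\xi_1-\xi_2|\,(\rho(\xi_1)+\rho(\xi_2))$.
5. Consider a velocity $(1+\eta)\xi/(1-\mu\xi)$ with $|\eta|$ below a small absolute constant. Along it $|\xi|$ is nondecreasing. Where $|\xi|\ge1/2$, the function $\ell(\cdot,t)$ decreases along it at a rate $\gtrsim1/\rho$.

*Proof.* Write $r=|\xi|$, $n=1-\mu$, $\rho_0=1-\mu r$ and $\tau=1+n/2-r=(d+\theta)\rho$.

(1) We have $\rho_0=n(1-\mu/2)+\mu\tau>0$. Hence $\rho<2$ and
$$\operatorname{Re}(1-\mu\xi)\ge\rho_0\ge n/2+\mu\theta\rho\ge\theta\rho.$$
It follows that $n\le2\rho$, that $|1-\xi|\le\rho+nr\le4\rho$, and that $\ell\le n/2+|1-\xi|\le5\rho$. On $[0,1]$ we have $\tau\ge\rho/2$.

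(2) Use $\partial_t\tau=-\delta/2$ and $|\partial_t\rho|\le3\delta/2$. In the layer, also use $d+\theta\le1/10$.

(3) Here $\tau\le\rho/10$, so $r\ge4/5$. From $\rho_0\le n+\tau$ we get $r-1\ge(\rho_0-3\tau)/2$. Since $\log r\ge1-1/r$,

$$\log|w|=\log r+\mu(1-r)+\frac{\rho^2-\rho_0^2}2\ge\frac{(r-1)\rho_0}r+\frac{\rho^2-\rho_0^2}2\ge\frac{\rho^2}3-\frac{3\rho^2}{16}.$$

(4) Integrate $w'=(1-\mu\xi)e^{\mu(1-\xi)}$ along the segment. This gives the upper bound. By (1) it also gives the lower bound when $|\xi_1-\xi_2|$ is below a small constant. The remaining case follows by compactness in $(\mu,\xi_1,\xi_2)$, because $\zeta e^{-\zeta}$ is injective on the closed unit disc. Indeed, at $\zeta=e^{i\phi}$ its argument $\phi-\sin\phi$ is strictly increasing.

(5) Write $1-\mu\xi=\rho e^{i\phi}$, so that $\cos\phi\ge1/40$. For $\eta=0$, the derivatives along the velocity are

$$\dot r=\frac{r\cos\phi}\rho,\qquad \dot\rho=-\frac{\cos2\phi-\rho\cos\phi}\rho\ge-\frac{\cos\phi}\rho .$$

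Thus $\dot\ell\le-(r-\theta)\cos\phi/\rho$. A nonzero $\eta$ changes these derivatives by $O(|\eta|r/\rho)$. ∎

On the disc of radius $\ell(\xi)/20$ about $\xi$, both $\ell$ and $\rho$ vary by bounded factors. By Cauchy's estimate, bounds on holomorphic functions by powers of $\rho$ and $\ell$ may therefore be differentiated at the cost of a factor $1/\ell$.

**Lemma 2.** Let $t<T$, $b_1,b_2\ge0$ and $|s|\le2$. If $\varphi$ is holomorphic in $D_t$ and $|\varphi|\le(b_1\rho^s+b_2\rho^{s+2})d^{-1/2}$ in the layer, then the same bound holds in $D_t$ up to a constant factor.

*Proof.* By Lemma 1(1), the holomorphic function $(1-\mu\xi)^s\big(\sqrt{b_1}+\sqrt{b_2}(1-\mu\xi)\big)^2$ has modulus comparable to $b_1\rho^s+b_2\rho^{s+2}$. Divide $\varphi$ by it and apply the maximum principle on the compact set $\{d\ge1/20\}$, where $d\asymp1$. ∎

Let $\mathcal H$ be the space of functions that are continuous on $\{(\xi,t):0\le t<T,\ \xi\in D_t\}$ and holomorphic in $\xi$. Put

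$$b=\frac{\xi\,(1-\delta(1-\xi))}{1-\mu\xi}.$$

**Lemma 3.**

1. If $\xi\in D_t$ and $s\le t\le T$, then $d(\xi,s)\ge\min(d(\xi,t),1/20)$. Moreover,
$$\int_0^t\omega(s)\,d(\xi,s)^{-3/2}ds\lesssim d(\xi,t)^{-1/2}.$$
2. Let $R\in\mathcal H$ satisfy $R(0,t)=0$ and $|R'|\le m(\omega+\rho^{-2})\rho\,\ell^{-1/2}$. Then $G_t+bG'=R$, $G(\cdot,0)=0$, has a solution in $\mathcal H$, given by (5) below, with
$$G(0,t)=0,\qquad|G'|\lesssim m\rho^{1/2},\qquad|G''|\lesssim m\,\ell^{-1/2}.$$

*Proof.* (1) Once $\xi$ enters the layer, $d$ decreases at a rate $\gtrsim\omega$. On that time interval use $d$ as the integration variable. The earlier times contribute $O(1)$.

(2) Let $\xi(s)$ be the trajectory of $b$ ending at $\xi$ at time $t$. By Lemma 1(2) and 1(5), the disc $|\xi|\le1/2$ is backward invariant, and outside it

$$-\frac{d\ell}{ds}\gtrsim\rho\,(\omega+\rho^{-2}).$$

So $\xi(s)\in D_s$ for $0\le s\le t$. Outside that disc we also have $|d\rho/ds|\lesssim1/\rho\lesssim-d\ell/ds$. Hence $\rho(t)\le\rho(s)+C\ell(s)$, and therefore $\rho(s)\gtrsim\rho(t)+\ell(s)$.

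Along trajectories, $dw/ds=w$. By Lemma 1(4) we may use $w$ as a coordinate, and then

$$\partial_w^jG(\xi,t)=\int_0^te^{-j(t-s)}(\partial_w^jR)(\xi(s),s)\,ds\qquad(j=0,1,2). \tag{5}$$

Since $|w'|\asymp\rho$,

$$|\partial_wR|\lesssim m(\omega+\rho^{-2})\ell^{-1/2},\qquad|\partial_w^2R|\lesssim m(\omega+\rho^{-2})\rho^{-1}\ell^{-3/2}.$$

Also $e^{-(t-s)}m(s)\le e^{-(t-s)/2}m(t)$. So for $j=1,2$, the times with $|\xi(s)|\le1/2$ contribute $O(m(t))$. For the other times use $\lambda=\ell(s)$ as the integration variable. With $m,\rho,\ell$ evaluated at $(\xi,t)$, this gives

$$|G_w|\lesssim m+m\int_0^\infty\frac{d\lambda}{(\rho+\lambda)\lambda^{1/2}}\lesssim m\rho^{-1/2},\qquad |G_{ww}|\lesssim m+\frac m{\rho^2}\int_\ell^\infty\frac{d\lambda}{\lambda^{3/2}}\lesssim m\rho^{-2}\ell^{-1/2}.$$

The chain rule finishes the proof. ∎

## 4. The hodograph ansatz

### The data

Let $f^0,g^0$ be the functions $f,g$ formed from the untranslated datum. They are power series in $\varepsilon e^{-i\alpha}$ without constant term, with $n$-th coefficients at most $\sqrt2K^n$ in modulus. The first coefficient of $f^0$ is $-1/2$. Inverting that series near zero gives

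$$\varepsilon e^{-i\alpha}=-2f^0e^{\chi(f^0)},\qquad g^0=\Gamma(f^0). \tag{6}$$

Here $\chi$ and $\Gamma$ vanish at $0$, and are holomorphic and $O(1)$ on a disc depending only on $K$.

### The unknowns

Consider tuples $x=(h,G_1,A_1,A_0,Z)$, where $h,G_1\in\mathcal H$, $A_1\in C([0,T))$ and $A_0,Z\in\mathbb C$, with $G_1(0,t)=0$ and $A_1(0)=0$. Let $\mathcal B$ be the complex Banach space of such tuples whose closed unit ball is given by

$$\begin{gathered}|h(1,t)|\le L^3\delta\,y_1,\qquad|h'(1,t)|\le L^3\delta(1-\mu),\qquad|h''|\le L^3\delta\,d^{-1/2},\\ |G_1'|\le m\rho^{1/2},\qquad|G_1''|\le m\,\ell^{-1/2},\qquad|A_1|\le L\delta,\qquad|A_0|,|Z|\le L^2\delta .\end{gathered} \tag{7}$$

For $x$ in this ball,

$$|h'|\lesssim L^3\delta\rho,\qquad|h(\xi,t)-h(1,t)|\lesssim L^3\delta\rho^2. \tag{8}$$

To see this, integrate from $1$ to $\xi_0=1-\rho(\xi)/2$ along the real axis, where $d\ge9/20$. Then integrate along $(1-s)\xi_0+s\xi$, $0\le s\le1$. Since $\ell(\xi_0)\gtrsim\rho(\xi)$, concavity of $\ell$ and convexity of $\rho$ give $d\gtrsim1-s$ on this segment. Both pieces have length $O(\rho(\xi))$.

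Define

$$a=-2\delta(1+A_0+A_1),\qquad X=i(y+\log w+h),\qquad G=\Gamma\big(a(0)e^{-t}w\big)+G_1 .$$

The first term of $G$ is annihilated by $\partial_t+b\partial_\xi$. We have

$$X'=\frac{i(1-\mu\xi+\xi h')}\xi,\qquad|X'|\asymp\frac\rho{|\xi|},\qquad|G'|\lesssim m\rho^{1/2},\qquad|G''|\lesssim m\,\ell^{-1/2}. \tag{9}$$

Moreover $X(1,t)=iy(1+O(\delta^{1/2}))$. If $\rho(\xi)\le1/8$, then every point $\zeta$ of the segment from $1$ to $\xi$ satisfies

$$|\zeta|\ge1/2,\qquad\rho(\zeta)\le2\rho(\xi),\qquad|X(\zeta)-X(1)|\lesssim\rho(\xi)^2. \tag{10}$$

**Lemma 4.** Let $t<T$. The map $X$ sends $D_t\setminus\{0\}$ biholomorphically onto a domain $\Omega\subset\mathbb C/2\pi\mathbb Z$. This domain contains $\{\operatorname{Im}\alpha\le0\}$ and is invariant under downward translation. Moreover,

$$\operatorname{Im}X\ge y/2+\rho^2/10\ \text{ in the layer},\qquad\rho^2\gtrsim[X]\ \text{ where }\operatorname{Im}X\le0. \tag{11}$$

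Define $f,g$ on $\Omega$ by

$$f(X(\xi))=a\xi,\qquad g(X(\xi))=G(\xi).$$

Then each $\varphi\in\{f,g\}$ satisfies

$$|\varphi(\alpha)|\lesssim\delta e^{\operatorname{Im}\alpha-y}\lesssim\delta,\qquad|\varphi(\alpha)-\varphi(\beta)|\lesssim\delta[\alpha-\beta]^{1/2}\qquad(\alpha,\beta\in\Omega), \tag{12}$$

$$|\varphi_\alpha(\alpha)|\lesssim\delta e^{-y}[\alpha]^{-1/2}\qquad(\operatorname{Im}\alpha\le0). \tag{13}$$

*Proof.* Let $W=we^h=e^{-iX-y}$. By Lemma 1 and (8),

$$|W(\xi_1)-W(\xi_2)|\gtrsim|\xi_1-\xi_2|(\rho(\xi_1)+\rho(\xi_2))\gtrsim|\xi_1-\xi_2|^2. \tag{14}$$

This proves injectivity. Together with $|W|\asymp|\xi|$ and (9), it proves (12).

Upward translation corresponds to the velocity $\xi/(1-\mu\xi+\xi h')$. By Lemma 1(5), its backward trajectories stay in compact subsets of $D_t$. This proves the invariance.

The first part of (11) follows from Lemma 1(3) and (8). It shows that $|W|>e^{-y}$ on the boundary of $\{d\ge1/20\}$. Since $W(0)=0$, the image of this set contains the disc $|W|\le e^{-y}$. Thus $\Omega$ contains $\{\operatorname{Im}\alpha\le0\}$.

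The second part of (11) is trivial if $\rho>1/8$. Otherwise (10) and $\operatorname{Im}X\le0$ give first $y\lesssim\rho^2$ and then $|X|\lesssim\rho^2$. Finally, $|\varphi_\alpha|\lesssim\delta|\xi|/\rho$ gives (13). ∎

To obtain holomorphic dependence on the unknowns, we let a second point $\tilde x$ of the unit ball supply the complex conjugates. With $\tilde f,\tilde g$ formed from $\tilde x$, put

$$u=f+\tilde f^*+\text{const},\quad v=g+\tilde g^*+\text{const},\quad \nu=\frac{Z+\overline{\tilde Z}}2,\quad\sigma=\frac{i(Z-\overline{\tilde Z})}2 .$$

Thus $Z=\nu-i\sigma$. Define $p,q$ from $u,v$ by the linear relations of Section 2. The two time-dependent constants are the small ones for which $e^p$ and $e^q$ have mean one. They are $O(\delta^2e^{-2y})$. When $\tilde x=x$, the parameters $\nu,\sigma$ are real and $q=p^*$.

The functions $p,q$ are holomorphic near $\Omega^+\cup\mathbb R$, where $\Omega^+=\Omega\cap\{\operatorname{Im}\alpha>0\}$. They satisfy (12) on $\Omega^+\cup\mathbb R$. On $\mathbb R$, the functions $p_\alpha,q_\alpha,\Lambda u,\Lambda v$ obey the bound in (13).

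## 5. Nonlinear estimates

**Lemma 5.** Let $S\in\{S_u,S_v\}$. For $\alpha\in\Omega^+$ and $Y=\min(1,\operatorname{Im}\alpha)$,

$$|S|\lesssim\delta^2e^{-y}Y^{-1/4},\qquad|S_\alpha|\lesssim\delta e^{-y}\Big(\delta Y^{-5/4}+(|p_\alpha|+|q_\alpha|)Y^{-1/2}\Big).$$

*Proof.* Let $\alpha\in\Omega^+\cup\mathbb R$ and $\beta\in\mathbb R$, with $|\operatorname{Re}\alpha-\beta|\le\pi$. Integrate $e^p$ from $\beta$ to $\operatorname{Re}\alpha$ and then vertically to $\alpha$, as Lemma 4 permits. By (12), $z(\alpha)-z(\beta)=\alpha-\beta+O(\delta)$. If $|\alpha-\beta|\le1$, we also get

$$z(\alpha)-z(\beta)=e^{p(\alpha)}(\alpha-\beta)\big(1+O(\delta|\alpha-\beta|^{1/2})\big).$$

So $k$ is holomorphic in $\alpha$, with a removable singularity at $\beta$. Its derivative is

$$\partial_\alpha k=2p_\alpha e^{2p(\alpha)-p(\beta)}\cot\frac{z(\alpha)-z(\beta)}2-\frac12\Big(e^{3p(\alpha)-p(\beta)}\csc^2\frac{z(\alpha)-z(\beta)}2-\csc^2\frac{\alpha-\beta}2\Big).$$

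The two expansions of $z(\alpha)-z(\beta)$ now give

$$|k|\lesssim\delta[\alpha-\beta]^{-1/2},\qquad|\partial_\alpha k|\lesssim\frac{|p_\alpha(\alpha)|+|q_\alpha(\alpha)|}{[\alpha-\beta]}+\frac\delta{[\alpha-\beta]^{3/2}} .$$

The kernel of $E[q]$ and the kernel $(c(\alpha)-c(\beta))/(1-e^{i(\alpha-\beta)})$ satisfy the same bounds.

We use the elementary inequalities

$$\int_0^{2\pi}\frac{d\beta}{[\beta]^{1/2}[\alpha-\beta]^{1/2}}\lesssim\log\frac2{[\alpha]},\qquad\int_0^{2\pi}\frac{d\beta}{[\beta]^{s}[\alpha-\beta]^{r}}\lesssim Y^{1-s-r}\quad(0\le s<1<s+r).$$

Together with (13), they bound the first two terms of $S$ by $C\delta^2e^{-y}[\alpha]^{-1/4}$. They also give the claimed bound for the derivatives of those terms.

The bound $C\delta^2e^{-y}[\alpha]^{-1/4}$ for $cE_u,cE_v$ holds on the real axis too. The second inequality, with $s=1/4$ and $r=1,2$, then handles the third term and its derivative. ∎

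By (4), $\mathcal F$ and $\mathcal G$ extend holomorphically to $\Omega$. They vanish at $-i\infty$. From now on we regard functions of $\alpha$ as functions of $\xi$ through $\alpha=X(\xi,t)$. Then $\mathcal F,\mathcal G$ are holomorphic in $D_t$ and vanish at $0$.

Let $S_1(t)$ and $c_1(t)$ be the values of $S_u$ and $c$ at $\xi=1$. Define

$$V=\frac{(S_1\xi-\mathcal F)X'}a,\qquad N=\frac12+\delta\xi-iV,\qquad R=\mathcal G+\Big(\frac V{X'}+b\Big)G' .$$

These are holomorphic in $D_t$, and $R(0,t)=0$. We shall solve

$$\dot a=S_1,\qquad h_t=N,\qquad G_t+bG'=R. \tag{15}$$

**System (15) implies (3).** Indeed, $X_t=i(h_t-\frac12-\delta\xi)=V$. Differentiating $f(X,t)=a\xi$ and $g(X,t)=G$ in $t$ then gives $f_t=\mathcal F$ and $g_t=\mathcal G$.

Where $\operatorname{Im}X>0$, put $J=(S_u-S_1\xi)/a$. There (4) yields

$$N=\frac12+\delta\xi-c+iJX',\qquad R=\Big(b-\frac{2ic}{X'}\Big)G'-JG'-S_v. \tag{16}$$

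**Lemma 6.** For $x,\tilde x$ in the unit ball, $|S_1|\lesssim\delta^2\omega$ and

$$\begin{aligned}N(1,t)&=-\delta(A_0+\nu)+O(m+\delta e^{-y}),\\ N'(1,t)&=-\delta A_0+O\big(L\delta^2+L\delta\omega(1-\mu)\big),\\ |N''|&\lesssim L\delta\,\omega\,d^{-3/2},\\ |R'|&\lesssim L^{-1}m(\omega+\rho^{-2})\rho\,\ell^{-1/2}.\end{aligned}$$

*Proof.* **Step 1: the coefficients.** Let

$$U=\{\xi\in D_t:\ |\xi|\ge1/2,\ \operatorname{Im}X\ge(y_1+\rho^2)/10\}.$$

This set contains the layer by (11). It contains $1$ because $\rho(1)=1-\mu\le y_1$. On $U$ we have $Y\gtrsim y_1+\rho^2$ and $|X'|\asymp\rho$.

Write $p+q=a\xi+\psi$, so that $\psi=G+\tilde f^*+\tilde g^*+\text{const}$. By (9) and (13), on $U$,

$$|\psi'|\lesssim m\rho^{1/2}+\delta e^{-y}Y^{-1/2}\rho\lesssim\min(\delta,\ L\delta\omega\rho). \tag{17}$$

Here we used $\rho\gtrsim1-\mu$. In the same way $|p'|+|q'|\lesssim\delta$. Hence $c=\frac12+O(\delta)$ and $c'=O(\delta)$. By (10) and (12), $|\psi(\xi)-\psi(1)|\lesssim\delta\rho$. Lemma 5 gives, on $U$,

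$$|S|\lesssim\delta^2e^{-y}y_1^{-1/4},\qquad|S'|\lesssim\delta^2e^{-y}Y^{-3/4}\lesssim\delta^2\min(\omega,\rho^{-3/2}). \tag{18}$$

In particular $|S_1|\lesssim\delta^2\omega$.

We claim that $|S_u-S_1|\lesssim\delta^2\omega\rho$ in the layer. If $\rho^2/y_1$ is below a small constant, (10) shows that the segment from $1$ to $\xi$ lies in $U$, and we integrate the second bound in (18). Otherwise the first bound in (18) suffices. Thus, in the layer,

$$|J|\lesssim\delta\omega\rho,\qquad|J'|\lesssim\delta\omega. \tag{19}$$

**Step 2: the function $N$.** Split $N=N_0+N_1$, where $N_0=\frac12+\delta\xi-c_1e^{a(1-\xi)}$. Then $N_1$ is holomorphic in $D_t$. On $U$,

$$N_1=-c_1e^{a(1-\xi)}\big(e^{\psi(1)-\psi(\xi)}-1\big)+iJX' .$$

So $N_1(1)=0$. Step 1, together with $\delta\le\omega$ and $|X''|\lesssim d^{-1/2}$, gives

$$|N_1'|\lesssim L\delta\omega\rho\,d^{-1/2}$$

in the layer. By Lemma 2 this holds in all of $D_t$. Cauchy's estimate then gives $|N_1''|\lesssim L\delta\omega d^{-3/2}$.

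Since $\psi(1)=O(m+\delta e^{-y})$,

$$c_1=(\tfrac12+\delta\nu)e^{-a-\psi(1)}=\tfrac12+\delta+\delta(A_0+\nu)+O(m+\delta e^{-y}).$$

Finally, $N_0(1)=\frac12+\delta-c_1$, $\ N_0'(1)=\delta+ac_1=-\delta A_0+O(L\delta^2)$, and $N_0''=O(\delta^2)$. The three estimates for $N$ follow.

**Step 3: the function $R$.** In the layer,

$$b-\frac{2ic}{X'}=\frac{\xi\,\eta}{1-\mu\xi},\qquad\eta=1-\delta(1-\xi)-\frac{2c}{1+\xi h'/(1-\mu\xi)} .$$

By (7), (8) and Step 1, $|\eta|\lesssim\delta^{1/2}$ and $|\eta'|\lesssim\delta^{1/2}\rho^{-1}d^{-1/2}$. By (9), (18) and (19), the derivatives of the three terms of $R$ in (16) are bounded by constant multiples of

$$\delta^{1/2}m\rho^{-3/2}d^{-1/2},\qquad\delta m\,\omega\rho^{1/2}d^{-1/2},\qquad\delta^2\rho^{-3/2}.$$

Since $\delta^{1/2}\le1/L$ and $\delta^2\le m/L$, we obtain

$$|R'|\lesssim L^{-1}m(\rho^{-3/2}+\omega\rho^{1/2})d^{-1/2}.$$

This is the claimed bound, and Lemma 2 extends it to $D_t$. ∎

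## 6. The series and its Catalan majorant

Moore's relation (2) says exactly that $\varepsilon e^{y(0)}=4\delta$. By (6), the conditions $f(\cdot,0)=f^0(\cdot+\sigma)$ and $g(\cdot,0)=g^0(\cdot+\sigma)$ therefore hold if

$$h(\xi,0)=h^0(\xi):=i\sigma+\log(1+A_0)+\chi(a(0)\xi),\qquad G_1(\xi,0)=0. \tag{20}$$

Put

$$\lambda_0=h^0(1)+\int_0^TN(1,s)\,ds,\qquad\lambda_1=(h^0)'(1)+\int_0^TN'(1,s)\,ds .$$

Define $\Phi(x,\tilde x)=(h^\sharp,G_1^\sharp,A_1^\sharp,A_0^\sharp,Z^\sharp)$ by

$$h^\sharp=h^0+\int_0^tN\,ds-\mu\big(\lambda_0+\lambda_1(\xi-1)\big),$$

$$(\partial_t+b\partial_\xi)G_1^\sharp=R,\qquad G_1^\sharp(\cdot,0)=0,$$

$$A_1^\sharp=-\frac1{2\delta}\int_0^tS_1\,ds,\qquad A_0^\sharp=A_0+\lambda_1,\qquad Z^\sharp=Z+\lambda_0 .$$

If $x=\Phi(x,x)$, then $\lambda_0=\lambda_1=0$, so (15) and (20) hold.

**Proposition 7.** On the product of the open unit balls, $\Phi$ is a $\mathcal B$-valued map, holomorphic in $x$ and antiholomorphic in $\tilde x$. It satisfies $\|\Phi\|\le C_0/L$, where $C_0$ depends only on $K$.

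*Proof.* By the implicit function theorem, $X^{-1}$ is continuous in $t$ and holomorphic in $x$. The functions $N,R$ are given by (16) in the layer, which does not depend on $x$, and by Cauchy's formula elsewhere. So $N,R\in\mathcal H$. Their point values, and $S_1(t)$, are holomorphic on $\mathcal B\times\overline{\mathcal B}$, where $\overline{\mathcal B}$ is the conjugate space.

Lemma 6 and $\delta T=1$ give

$$\lambda_0=i\sigma+A_0-(A_0+\nu)+O(L\delta)=-Z+O(L\delta),\qquad\lambda_1=-A_0+O(L\delta).$$

Hence $|A_0^\sharp|+|Z^\sharp|\lesssim L\delta$ and $|\lambda_0|+|\lambda_1|\lesssim L^2\delta$. Also $|A_1^\sharp|\lesssim\delta$. Next,

$$h^\sharp(1,t)=(1-\mu)\lambda_0-\int_t^TN(1,s)\,ds=O(L^2\delta\,y_1),$$

$$(h^\sharp)'(1,t)=(1-\mu)\lambda_1-\int_t^TN'(1,s)\,ds=O\big(L^2\delta(1-\mu)\big).$$

Lemmas 3 and 6 give

$$|(h^\sharp)''|\lesssim L\delta\,d^{-1/2},\qquad|(G_1^\sharp)'|\lesssim L^{-1}m\rho^{1/2},\qquad|(G_1^\sharp)''|\lesssim L^{-1}m\,\ell^{-1/2}.$$

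Thus every bound in (7) is improved by a factor $O(1/L)$.

The norm of $\mathcal B$ is a supremum of weighted point evaluations of the components and their derivatives. Each such evaluation of $\Phi$ is holomorphic on complex lines in $\mathcal B\times\overline{\mathcal B}$. A bounded map with this property is holomorphic, by Cauchy's estimates. ∎

Fix $L=\max(1,8eC_0)$ and put $M=C_0/L$. From now on implicit constants may depend on this $L$.

Expand $\Phi$ in its Taylor series and restrict to the diagonal. Cauchy's inequalities and polarization (see [5]) give

$$\Phi(x,x)=\sum_{n\ge0}\Phi_n(x,\dots,x)\qquad(\|x\|<1),$$

where $\Phi_n$ is real $n$-linear and $\|\Phi_n\|\le Mn^n/n!\le Me^n$. Define

$$x_0=\Phi_0,\qquad x_k=\sum_{n=1}^k\ \sum_{k_1+\dots+k_n=k-n}\Phi_n(x_{k_1},\dots,x_{k_n}).$$

As in [6], each $x_k$ is obtained by solving linear problems forced by earlier terms.

The Catalan number $\mathcal C_k\le4^k$ counts rooted plane trees with $k$ edges. Splitting a tree at its root gives

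$$\mathcal C_k=\sum_{n=1}^k\ \sum_{k_1+\dots+k_n=k-n}\mathcal C_{k_1}\cdots\mathcal C_{k_n}.$$

By induction,

$$\|x_k\|\le\mathcal C_k\,M(eM)^k\le2^{-k}M .$$

So $x=\sum x_k$ converges, and $\sum\|x_k\|\le2M<1/e$. The multilinear expansion of $\Phi(x,x)$ is therefore absolutely convergent. Rearranging it gives $\Phi(x,x)=x$.

## 7. Proof of the Theorem

The fixed point solves (15) and (20), and hence (3) with the translated datum. By Section 2 it yields a solution of (1). This solution is $C^1$ in time and holomorphic in a strip, locally uniformly for $t<T$. It is thus the unique analytic solution [16]. Set

$$\alpha_*=\sigma=O(\delta),\qquad T_*=(1+2\delta\nu)T=T+O(\delta).$$

We continue to use the normalized variables, in which $(\alpha_*,T_*)$ becomes $(0,T)$.

**Parts (a) and (b).** We have $|\dot a|\lesssim\omega$. On each compact subset of $D_T$, Lemma 6 and (15) bound $|h_t|+|G_t|$ by a multiple of $1+\omega$. So $a,h,G$ have limits as $t\to T$, locally uniformly in $D_T$. The bounds (8), (9) and (14) persist at $t=T$.

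For real $\alpha$ let $\xi(\alpha,t)=X(\cdot,t)^{-1}(\alpha)$. By (11) this point satisfies $d\ge1/20$ and $\rho^2\gtrsim[\alpha]$. If $[\alpha]\ne0$, its limit points as $t\to T$ therefore lie in $D_T$. By (14) there is only one, namely $X(\cdot,T)^{-1}(\alpha)$, and it depends analytically on $\alpha$. This proves (b).

The uniform bound (12) upgrades this convergence to uniform convergence of $p$ on $\mathbb R$. It also gives the $C^{1/2}$ estimate. This proves (a).

**Part (c).** On $\{d\ge1/20\}$, Lemmas 3(1) and 6 give $|N''(\xi,s)|\lesssim\delta\omega(s)$ for all $s\le t$. For each $s<T$, the function $N''(\cdot,s)$ is continuous at $1$. By dominated convergence, as $(\xi,t)\to(1,T)$ within this set,

$$-iX''=-\xi^{-2}+h''\to-\gamma,\qquad\gamma:=1-(h^0)''(1)-\int_0^TN''(1,s)\,ds=1+O(\delta).$$

Also $X'(1,t)=O(T-t)$. Since $J(1)=0$, we have $X_t(1,t)=-ic_1$. As $X(1,t)\to0$, it follows that

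$$-iX(1,t)=\int_t^Tc_1\,ds=(c_*+o(1))(T-t),\qquad c_*=\frac{1+2\delta\nu}{2|z_\alpha(0,T)|^2}.$$

Here $c_1\to c_*$ by (12) and part (a). In the normalized variables, $\Theta=c_*(T-t)+i\alpha$.

Let $\Theta\to0$ and $\xi=\xi(\alpha,t)$. By (14), $\xi\to1$. The set $\{\ell\ge\rho/20\}$ is convex and contains both $1$ and $\xi$. Taylor's formula on the segment between them gives

$$-i\alpha=(c_*+o(1))(T-t)-\Big(\frac\gamma2+o(1)\Big)(1-\xi)^2,\qquad-iX'(\xi)=(\gamma+o(1))(1-\xi)+O(T-t).$$

Thus $1-\xi=(2\Theta/\gamma)^{1/2}(1+o(1))$. The root is the principal one, because $1-\mu\xi=1-\xi+O(|\Theta|)$ has positive real part. Therefore

$$f_\alpha=\frac a{X'}=i\sqrt2\,\delta\,\kappa\,\Theta^{-1/2}(1+o(1)),\qquad\kappa=\frac{1+A_0+A_1(T)}{\sqrt\gamma}=1+O(\delta).$$

By (9), $g_\alpha=G'/X'=O(\rho^{-1/2})=O(|\Theta|^{-1/4})$. Part (c) now follows from

$$\frac{z_{\alpha\alpha}}{z_\alpha}=p_\alpha=(1-i)\operatorname{Re}f_\alpha+(1+i)\operatorname{Re}g_\alpha .$$

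**Part (d).** Let $t=T$ and $[\alpha]\neq0$. The argument for (b), applied with $h=0$, gives $\xi_0\in D_T$ with $\xi_0e^{1-\xi_0}=e^{-i\alpha}$. Since $|\xi_0|<1$, Lagrange inversion gives

$$\xi_0=\sum_{n\ge1}\frac{n^{n-1}e^{-n}}{n!}e^{-in\alpha}.$$

For $\xi=\xi(\alpha,T)$, Lemma 1(4) and (8) give

$$|\xi-\xi_0|\,\rho(\xi)\lesssim|w(\xi)-w(\xi_0)|=|e^{-h(\xi,T)}-1|\lesssim\delta\rho(\xi)^2 .$$

So $f=-2\delta\xi_0+O(\delta^2)$. Both $g(\cdot,T)$ and the mean of $p$ are $O(\delta^2)$. Hence

$$z_\alpha=e^p=1-2\delta(1-i)\operatorname{Re}\xi_0+O(\delta^2).$$

By continuity this also holds at $\alpha=0$. ∎

**Remark.** The theorem concerns small amplitudes and times up to $T_*$. Wu [18, Theorem 1] proved that a solution of (1) in $H^1_tL^2_{\rm loc}\cap L^2_tH^1_{\rm loc}$ that is uniformly bi-Lipschitz in $\alpha$, with $\log z_\alpha$ continuous, is analytic in $\alpha$ at every interior time. So our solution cannot be continued past $T_*$ in that class.
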